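# Superdiffusivity of the two-dimensional self-repelling Brownian polymer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary self-repelling Brownian polymer in the plane satisfies $\mathbb E|X_t|^2\asymp t\sqrt{\log t}$ at every fixed coupling, as conjectured by Tóth and Valkó. For their anisotropic polymer we prove the conjectured $t(\log t)^{2/3}$ law with its exact constant, and an invariance principle. The proof is a high-order corrector expansion in the sense of Fannjiang and Komorowski, with renormalised and scale-ordered correctors.

## 1. Introduction

### The model

Let $V$ be a real radial Schwartz function on $\mathbb R^2$ with $\hat V(p)=\int e^{-ip\cdot x}V(x)\,dx\ge0$ and $\hat V(0)=1$. Put $m(dp)=(2\pi)^{-2}\hat V(p)\,dp$. We treat two cases together:

- **(I)** isotropic: $\Pi=\mathrm{Id}$ and $u(p)=p/|p|$;
- **(A)** anisotropic: $\Pi=e_1\otimes e_1$ and $u(p)=e_1$.

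Let $\omega$ be the smooth centred stationary Gaussian vector field with
$$\mathbb E[\omega(x)\otimes\omega(0)]=\int e^{ip\cdot x}\,u(p)\otimes u(p)\,m(dp).$$
In case (I) it is the gradient of the mollified Gaussian free field. Given $\nu>0$ and an independent Brownian motion $B$, the polymer solves $X_0=0$ and
$$dX_t=\sqrt{2\nu}\,dB_t+\omega_t(X_t)\,dt,\qquad \omega_t=\omega-\int_0^t\Pi\nabla V(\cdot-X_s)\,ds. \tag{1}$$
For $\nu=1$ these are the two polymers of Tóth and Valkó [TV]. A linear time change turns the model with coupling constant $\gamma$ of [CG] into (1) with $\nu=1/(2\gamma)$.

### Previous results

The polymer [NRW, DR] is the continuum version of the "true" self-avoiding walk [APP]. It is diffusive in dimensions at least three [HTV] and superdiffusive in dimension one [TTV]. In the critical dimension two, the physics papers [APP, OP] predicted logarithmic corrections with conflicting exponents.

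To my knowledge, the best results at fixed coupling are those of [TV]. They hold in the sense of Laplace transforms:
$$\text{(I)}\ \ t\log\log t\lesssim \mathbb E|X_t|^2\lesssim t\log t,\qquad\text{(A)}\ \ t\sqrt{\log t}\lesssim\mathbb E|X_t|^2\lesssim t\log t .$$
The same paper conjectures that the true orders are $t(\log t)^{1/2}$ and $t(\log t)^{2/3}$. Cannizzaro and Giles [CG] proved an invariance principle for (I) at weak coupling, that is, for $\nu\to\infty$ on time scales $T$ with $\log T\asymp\nu^2$. The scaling limit of (A) is listed as an open question in [CMT].

Sharp results are known for other critical models: diffusion in the curl of the free field [CHT, CMOW, ABK], the stochastic Burgers equation [CMT], and asymmetric exclusion [Y, M].

### New results

For $\nu t\ge1$ set
$$\mathsf D_t=\Big(\nu^2+\frac{\log \nu t}{4\pi}\Big)^{1/2}\ \text{ in (I)},\qquad \mathsf D_t=\Big(\nu^{3/2}+\frac{3\log \nu t}{8\pi\sqrt\nu}\Big)^{2/3}\ \text{ in (A)}.$$

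**Theorem 1.** In case (I), for every $\nu>0$ there are $c,C>0$ such that, for all large $t$,
$$c\,t\sqrt{\log t}\le \mathbb E|X_t|^2\le C\,t\sqrt{\log t}.$$
Moreover, there is $C_V$, depending only on $V$, such that
$$\Big|\frac{\mathbb E|X_t|^2}{4t\,\mathsf D_t}-1\Big|\le \frac{C_V}{\nu}\qquad\text{for all }\nu\ge1,\ t\ge1 .$$

**Theorem 2.** In case (A), for every $\nu>0$, as $t\to\infty$,
$$\mathbb E(X^1_t)^2=2\Big(\frac{3}{8\pi\sqrt\nu}\Big)^{2/3}\,t(\log t)^{2/3}\Big(1+O\big((\log t)^{-1/6}\big)\Big).$$

**Theorem 3.** Each of the following processes converges in law in $C([0,1];\mathbb R^2)$ to a standard planar Brownian motion.

1. In case (A), with $\nu$ fixed and $T\to\infty$: $\ t\mapsto\big(X^1_{Tt}/\sqrt{2T\mathsf D_T},\ X^2_{Tt}/\sqrt{2\nu T}\big)$.
2. In case (I), with $\nu\to\infty$ and $T=T(\nu)\ge1$ arbitrary: $\ t\mapsto X_{Tt}/\sqrt{2T\mathsf D_T}$.

Theorems 1 and 2 prove both polymer conjectures of [TV], in real time. Theorem 3(1) answers the question in [CMT]. Theorem 3(2) removes the relation between coupling and time scale required in [CG]. (The constant displayed in [CG] corresponds to normalising $m$ without the factor $(2\pi)^{-2}$.)

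In case (I) at fixed $\nu$, I do not prove the exact limiting constant or a Gaussian limit. As in [TV, CG], the initial profile is the stationary one.

### Method

Fannjiang and Komorowski [FK] treat a slowly mixing drift by a hierarchy of correctors. Each corrector is a resolvent applied to the convection term left by the previous one. The hierarchy telescopes into a martingale and a remainder, which is estimated by Wiener chaos calculus. We use this scheme, to an order that grows with time, with three changes.

1. The resolvent contains a scale-dependent diffusivity, an idea from [Y, CGT, CG].
2. Each new frequency is much larger than the previous ones, in the spirit of [CMOW, CMT]. This removes all combinatorial factors.
3. Each resolvent is evaluated at the *midpoint* of the incoming and outgoing total frequencies.

The third change addresses the obstacle specific to the polymer. Its drift is not divergence-free, and the convection term is singular when a new frequency cancels the sum of the previous ones. This is the "nuisance region" of [CG]. In [TV] the singularity is cancelled by parity for first-order test functions. The midpoint rule makes the cancellation exact at every order.

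**Notation.** $\|\cdot\|$ is the $L^2$ norm of a possibly complex random variable. From now on, constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $V$. Those in $\lesssim_\nu$ and $O_\nu(\cdot)$ may also depend on $\nu$, but are uniform over $\nu\ge1$. We put
$$N(p)=u(p)\cdot p,\qquad \rho(p)=|N(p)|=|\Pi p|,\qquad\text{so that }\ \Pi p=N(p)u(p).$$

## 2. The environment process

The process $\eta_t=\omega_t(X_t+\cdot)$ is Markov. With $b(\omega)=e_1\cdot\omega(0)$,
$$X^1_t=\sqrt{2\nu}\,B^1_t+Y_t,\qquad Y_t=\int_0^tb(\eta_s)\,ds .$$
The following stationarity and Yaglom reversibility go back to [TTV, HTV]. We include a proof covering both cases.

**Lemma 4.** The processes $(X_t,\eta_t)_{t\le T}$ and $(X_{T-t}-X_T,\,-\eta_{T-t})_{t\le T}$ have the same law. In particular, $\eta$ is stationary.

*Proof.* The field $-\Pi\nabla V(\cdot-x)$ is the covariance of $\omega$ with $\operatorname{div}\omega(x)$. Hence $h_t=\omega_t-\omega$ lies in the Cameron–Martin space $H$ of $\omega$, and
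$$\int_0^T\operatorname{div}\omega_t(X_t)\,dt=\langle\omega,h_T\rangle_H+\tfrac12\|h_T\|_H^2 .$$
Let $\mathbb P_0$ be the law under which $X/\sqrt{2\nu}$ is a Brownian motion independent of $\omega$. For almost every $\omega$ the drift has at most linear growth. By Girsanov's theorem and the Itô–Stratonovich correction, the law of $(X,\omega)$ has $\mathbb P_0$-density $\exp(S-\frac12\langle\omega,h_T\rangle_H-\frac14\|h_T\|_H^2)$, where
$$S=\frac1{2\nu}\int_0^T\omega_t(X_t)\circ dX_t-\frac1{4\nu}\int_0^T|\omega_t(X_t)|^2dt .$$
Put $\zeta=\omega+h_T/2$, so that $\omega_t=\zeta+h_t-h_T/2$. By the Cameron–Martin formula, $(X,\zeta)$ has $\mathbb P_0$-density $\exp(S-\frac18\|h_T\|_H^2)$.

The map $(X_t,\zeta)\mapsto(X_{T-t}-X_T,\,-\zeta(X_T+\cdot))$ preserves $\mathbb P_0$ and sends $\omega_t$ to $-\omega_{T-t}(X_T+\cdot)$. It therefore preserves $S$ and $\|h_T\|_H$, which proves the first claim. It follows that $\eta_T$ has the law of $-\omega$, which is that of $\omega$. ∎

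### Chaos calculus

Let $I_n(f)$, $f\in L^2(m^n)$, be the multiple Wiener integrals, normalised so that $\omega(x)=I_1(e^{ip\cdot x}u(p))$ and tensor products correspond to Wick products. Kernels need not be symmetric, and
$$\|I_n(f)\|^2=\frac1{n!}\int\Big|\sum_{\pi\in S_n}f\circ\pi\Big|^2dm^n .$$
Call $f$ *ordered* if it vanishes outside $\{\rho(p_1)<\dots<\rho(p_n)\}$. In that case $\|I_n(f)\|^2=\int|f|^2dm^n$. More generally, Cauchy–Schwarz gives, for a weight $w>0$,
$$\sum_\pi (w\mathbf 1_{f\ne0})\circ\pi\le C\quad\Longrightarrow\quad\|I_n(f)\|^2\le C\int\frac{|f|^2}{w}\,dm^n. \tag{2}$$

Fix $Q\in\mathbb R^2$ and put $K_n=Q+p_1+\dots+p_n$. Let $K$ be the operator that multiplies the $n$-th kernel by $K_n$. Let $\mathcal C$ consist of the finite sums of $I_n(f)$ with $(1+|K_n|^2)f\in L^2(m^n)$. On $\mathcal C$ define $G=-\nu|K|^2+A_++A_-$, where
$$A_+I_n(f)=I_{n+1}\big(i\,u(p_{n+1})\cdot K_n\,f\big),$$
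$$A_-I_n(f)=\sum_{j=1}^nI_{n-1}\Big(i\int u(p_j)\cdot(K_n-p_j)\,f\,m(dp_j)\Big).$$
The operator $A=A_++A_-$ is skew-symmetric. For $F\in\mathcal C$,
$$e^{iQ\cdot X_t}F(\eta_t)-F(\eta_0)-\int_0^te^{iQ\cdot X_s}GF(\eta_s)\,ds=M^F_t:=\sqrt{2\nu}\int_0^te^{iQ\cdot X_s}(iKF)(\eta_s)\cdot dB_s. \tag{3}$$

To see this, first take a polynomial in point values of $\omega$. Itô's formula gives the generator $-\nu|K|^2+\omega(0)\cdot iK+\partial$, where $\partial$ is differentiation in the direction $-\Pi\nabla V$. The product formula for Wiener integrals turns $\omega(0)\cdot iK$ into $A_+$ plus the $K_n$ part of $A_-$. Since $\partial I_1(f)=-i\int Nf\,dm$, the operator $\partial$ is the $-p_j$ part of $A_-$. Density of these polynomials and stationarity extend (3) to $\mathcal C$.

Put $JF(\omega)=F(-\omega)$ and $G^*=JGJ=-\nu|K|^2-A$. We use the norms
$$\|F\|_-=\big\||K|^{-1}F\big\|,\qquad \|F\|_T=\big\|(T^{-1}+\nu|K|^2)^{-1/2}F\big\|\le\nu^{-1/2}\|F\|_- .$$
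The next lemma is the usual forward–backward martingale estimate [LZ].

**Lemma 5.** If $g\in L^2$ has a finite chaos expansion, then
$$\Big\|\sup_{t\le T}\Big|\int_0^te^{iQ\cdot X_s}g(\eta_s)\,ds\Big|\Big\|\lesssim\sqrt T\,\|g\|_T .$$
If $g$ is in the first chaos, the same bound holds for the $L^4$ norm.

*Proof.* Write $g=(T^{-1}+\nu|K|^2)F$. Apply (3) to $F$, and also to $JF$ and the reversed process of Lemma 4, with martingale $\tilde M$. Adding gives
$$2\nu\int_0^te^{iQ\cdot X_s}(|K|^2F)(\eta_s)\,ds=M^F_t+e^{iQ\cdot X_T}(\tilde M_T-\tilde M_{T-t}).$$
By Doob's inequality the norm in question is $\lesssim\|F\|+\sqrt{\nu T}\|KF\|\lesssim\sqrt T\|g\|_T$. For $L^4$, use the Burkholder–Davis–Gundy inequality and the equivalence of Gaussian moments. ∎

The next lemma is a real-time substitute for the variational lower bound on the resolvent.

**Lemma 6.** Let $Q=0$ and $\psi\in\mathcal C$ with $\|G^*\psi\|_-<\infty$. Then
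$$T\,|\mathbb E[\psi b]|\le\Big(\|\psi\|+\sqrt{T/(2\nu)}\,\|G^*\psi\|_-\Big)\|Y_T\| .$$

*Proof.* Put $c_F(t)=\mathbb E[F(\eta_0)b(\eta_t)]$ and $\Lambda(F)=\int_0^T\!\int_0^tc_F(s)\,ds\,dt$. By Lemma 4, $c_F(t)=\mathbb E[JF(\eta_t)Jb(\eta_0)]$, so (3) gives $c_F'=c_{G^*F}$. Hence
$$\Lambda(G^*\psi)=\mathbb E[\psi(\eta_0)Y_T]-T\,\mathbb E[\psi b]. \tag{4}$$
Also, by (3),
$$\mathbb E[M^F_Tb(\eta_t)]=\mathbb E[M^F_tb(\eta_t)]=c_F(0)-c_F(t)-\int_0^tc_{GF}=2\nu\int_0^tc_{|K|^2F}.$$
Integrating in $t$ gives $2\nu\Lambda(|K|^2F)=\mathbb E[M_T^FY_T]$. Thus
$$|\Lambda(|K|^2F)|\le\sqrt{T/(2\nu)}\,\|KF\|\,\|Y_T\|.$$
Take $F=(\varepsilon+|K|^2)^{-1}G^*\psi$, let $\varepsilon\downarrow0$, and use (4). ∎

## 3. The corrector

### The running diffusivity

Let $d=\max(\nu,1/\nu,d_0)$, where $d_0=d_0(V)\ge1$ is chosen in Step 6 below. Constants in $\lesssim$ will not depend on $d_0$. For $r>0$ define
$$\text{(I)}\quad D(r)=\Big(d^2+\frac{\log_+(1/r)}{2\pi}\Big)^{1/2},\qquad \theta=1;$$
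$$\text{(A)}\quad D(r)=\Big(d^{3/2}+\frac{3\log_+(1/r)}{4\pi\sqrt\nu}\Big)^{2/3},\qquad \theta=\tfrac12 .$$
On $(0,1)$, $r|D'|$ equals $1/(4\pi D)$ in (I) and $1/(2\pi\sqrt{\nu D})$ in (A). In both cases
$$D\ge d,\qquad r|D'(r)|\le\min(1,1/\nu). \tag{5}$$

Set
$$\Sigma(s)=D(\rho(s))\,\rho(s)^2+\nu|s-\Pi s|^2\ \ge\ \nu|s|^2 .$$
By (5), $|\nabla\log\Sigma|\lesssim1/\rho$. Therefore, if $|k-s|\le\rho(s)/2$, the two ratios below are $\asymp1$ and
$$\Big|\frac{\Sigma(k)}{\Sigma(s)}-1\Big|+\Big|\frac{N(k)}{N(s)}-1\Big|+|u(k)-u(s)|\lesssim\frac{|k-s|}{\rho(s)}. \tag{6}$$

Let $F\ge0$ be supported in $(0,1]$, let $v=\Pi v$, and write $\rho=\rho(s)$. Polar coordinates in case (I), and integration over the second coordinate of $s$ in case (A), give
$$\int F(\rho)\frac{(u(s)\cdot v)^2}{\Sigma(s)}\frac{ds}{(2\pi)^2}=|v|^2\int F\,|D'|\,dr, \tag{7}$$
$$\int F(\rho)\frac{(s\cdot v)^2}{\Sigma(s)^2}\frac{ds}{(2\pi)^2}=\theta|v|^2\int F\,\frac{|D'|}{D}\,dr, \tag{8}$$
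$$\int F(\rho)\frac{\rho^2}{\Sigma(s)^2}\Big(\frac{|s|}{\rho}\Big)^{1/2}ds\lesssim\int F\,\Big(\frac D\nu\Big)^{1/4}\frac{|D'|}D\,dr. \tag{9}$$
Summing over an orthonormal basis of the range of $\Pi$ gives the versions of (7) and (8) with numerators $1$ and $\rho^2$. In both cases we also have, for any $F\ge0$,
$$\int F(\rho)\,\frac{ds}{|s|^2}=2\pi\int_0^\infty F\,\frac{dr}r. \tag{10}$$

### The hierarchy

Let $\chi$ equal $0$ on $[0,10]$, equal $1$ on $[20,\infty)$, and be linear in between. Put $\chi_a(r)=\chi(r/a)\chi(1/r)$. This function vanishes outside $[10a,\frac1{10}]$, equals $1$ on $[20a,\frac1{20}]$, and satisfies $|\chi_a'(r)|\lesssim1/r$.

Fix $\kappa>0$ and $Q$ with $|Q|\le\kappa$ and $\Pi Q=Q_1e_1$. Put
$$K_0=Q,\qquad v_0=e_1,\qquad a_0=r_0=\kappa,\qquad \phi_0=-i,$$
and, for $n\ge1$,
$$v_n=\Pi K_n,\qquad a_n=|K_n|,\qquad s_n=p_n+\tfrac12K_{n-1},\qquad r_n=\rho(s_n),$$
$$\phi_n(p_1,\dots,p_n)=i\,\phi_{n-1}\,\frac{(s_n\cdot v_{n-1})\,\chi_{a_{n-1}}(r_n)}{N(K_n)\,\Sigma(s_n)}. \tag{11}$$
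The midpoint rule is the use of $s_n=\frac12(p_n+K_n)$, the average of the incoming frequency $p_n$ and the outgoing total $K_n$. The corrector is
$$\phi=\sum_{n\ge1}I_n(\phi_n).$$

Where $\phi_n\ne0$, we have for $1\le j\le n$
$$10a_{j-1}\le r_j\le\tfrac1{10},\qquad|p_j-s_j|=|K_j-s_j|\le r_j/20. \tag{12}$$
So $\rho(p_j),\rho(K_j)$ lie within 5% of $r_j$, and $|p_j|,|K_j|$ lie within 5% of $|s_j|$. It follows that
$$r_j\ge9r_{j-1}\quad(1\le j\le n),\qquad\rho(p_j)\ge8|p_{j-1}|\quad(2\le j\le n). \tag{13}$$
Thus the $\phi_n$ are ordered and bounded, only finitely many are nonzero, and $\phi\in\mathcal C$.

Finally, put
$$y_n=D(r_n)/d,\qquad \Gamma_0=\mathbb E[b\phi],\qquad b_0=I_1\big(u(p_1)\cdot e_1\,(1-\chi_\kappa(r_1))\big).$$

**Proposition 7.** We have
$$-G\phi=b-iQ_1\Gamma_0-b_0+R,\qquad\text{with}\quad\|R\|_-^2\lesssim_\nu y_0^\theta. \tag{14}$$
The number $\Gamma_0$ is real, and
$$\Gamma_0=D(\kappa)-\nu+O_\nu(1),\qquad\|\phi\|^2\lesssim\frac{y_0^\theta}{\nu^2\kappa^2},$$
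$$|\langle\phi,b_0\rangle|\lesssim1,\qquad\|b_0\|_T^2\lesssim\nu^{-1}\log(2+\nu T\kappa^2).$$

## 4. Proof of Proposition 7

### Step 1. The energy of the hierarchy

Let $W_n=|v_n|^2|\phi_n|^2$. We claim that
$$\mathcal E:=\sum_{n\ge0}\int W_n\,y_n^{1/4}\,dm^n\lesssim y_0^\theta. \tag{15}$$
By (11), $W_n\le|\phi_{n-1}|^2(s_n\cdot v_{n-1})^2/\Sigma(s_n)^2$, and $r_{n-1}\le r_n\le 1$ on its support. So (8) gives, for $f\ge0$,
$$\int W_nf(y_n)\frac{dp_n}{(2\pi)^2}\le W_{n-1}\,\theta\int_1^{y_{n-1}}f(y)\frac{dy}y .$$
On the support of $\phi_n$ we have $|p_j|\le8^{j-n}$ for $j<n$. Since $\hat V$ is bounded and $\hat V(p)\le1+O(|p|)$, we get $\prod_{j\le n}\hat V(p_j)\lesssim1$ there, uniformly in $n$. Iterating the last display gives
$$\mathcal E\lesssim y_0^{1/4}+\sum_{n\ge1}\int_1^{y_0}\frac{\theta^n\log^{n-1}(y_0/y)}{(n-1)!}\,y^{1/4}\frac{dy}y=y_0^{1/4}+\theta\int_1^{y_0}\Big(\frac{y_0}y\Big)^\theta y^{1/4}\frac{dy}y .$$
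This proves (15), because $\theta>1/4$.

By (8) and (5),
$$\|\phi\|^2\lesssim\sum_{n\ge1}\int W_nr_n^{-2}dm^n\lesssim\mathcal E\int_\kappa^\infty\frac{|D'|}{r^2D}\,dr\lesssim\frac{\mathcal E}{\nu^2\kappa^2}.$$
Below we also use, on the support of $\phi_n$,
$$\int_{r_n\le\rho(s)\le1}\frac{\rho(s)^2}{\Sigma(s)^2}\,ds\lesssim\log y_n\lesssim y_n^{1/4}. \tag{16}$$

### Step 2. Contraction of the last variable

For $n\ge0$ define, with $s=p+K_n/2$,
$$\Gamma_n=\int(u(p)\cdot v_n)\,\frac{N(s)\,(u(s)\cdot v_n)}{N(K_n+p)\,\Sigma(s)}\,\chi_{a_n}(\rho(s))\,m(dp).$$
For $n=0$ this agrees with $\mathbb E[b\phi]$. The term $j=n+1$ of $A_-I_{n+1}(\phi_{n+1})$ equals $-I_n(\Gamma_n\phi_n)$ if $n\ge1$, and $iQ_1\Gamma_0$ if $n=0$. We claim that
$$\Gamma_n=|v_n|^2\big(D(a_n)-\nu+O_\nu(1)\big). \tag{17}$$
We make three replacements in the integral, and record each cost divided by $|v_n|^2$.

- Replace $u(p)$ by $u(s)$ and $N(K_n+p)$ by $N(s)$. By (5)–(7), the cost is $\lesssim\int_{a_n}^\infty(a_n/r)|D'|\,dr\le1$.
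- Replace $\hat V(p)$ by $1$. Since $|\hat V(p)-1|\lesssim|s|^{1/2}$, the cost is $\lesssim\nu^{-1}\int_{\rho\le1}|s|^{-3/2}ds\lesssim\nu^{-1}$.
- Replace $\chi_{a_n}$ by the indicator of $\{a_n\le r\le1\}$. By (5) and (7), the cost is $O(1)$.

By (7), what remains is $|v_n|^2(D(a_n)-d)$. Since $d-\nu=O_\nu(1)$, (17) follows.

### Step 3. The remainder

We have $b+A_+\phi=\sum_{n\ge0}I_{n+1}(i\,u(p_{n+1})\cdot v_n\,\phi_n)$. Hence the identity in (14) holds with $R=R^1+R^2+R^3+R^4$, where the first three terms have the following kernels for $n\ge1$:
$$R^1_n=\big(\nu|K_n|^2+\Gamma_n-\Sigma(K_n)\big)\phi_n,$$
$$R^2_n=\Sigma(K_n)\phi_n-i\,u(p_n)\cdot v_{n-1}\,\chi_{a_{n-1}}(r_n)\,\phi_{n-1},$$
$$R^3_{n+1}=-i\,u(p_{n+1})\cdot v_n\,\big(1-\chi_{a_n}(r_{n+1})\big)\,\phi_n .$$
The term $-R^4$ is the sum, over $n$, of the terms $j<n$ of $A_-I_n(\phi_n)$. By (15), it suffices to prove $\|R^i\|_-^2\lesssim_\nu\mathcal E$ for each $i$.

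We first deal with $b_0$. By (5)–(7),
$$|\langle\phi,b_0\rangle|\lesssim\int\chi_\kappa(1-\chi_\kappa)|D'|\,dr\lesssim1.$$
On the support of the kernel of $b_0$, either $|K_1|\gtrsim1$ or $\rho(K_1)\le21\kappa$. Hence
$$\nu\|b_0\|_T^2\lesssim1+\int_{\rho(k)\le21\kappa}\frac{dk}{(\nu T)^{-1}+|k|^2}\lesssim\log(2+\nu T\kappa^2).$$

### Step 4. The terms $R^1$ and $R^2$

Both have ordered kernels. By (5),
$$0\le D(\rho(K_n))-D(|K_n|)\le\log\frac{|K_n|}{\rho(K_n)}\le\frac{|K_n|}{\rho(K_n)} .$$
With (17) this gives $|R^1_n|\lesssim_\nu|K_n||v_n||\phi_n|$. Thus $\|R^1\|_-^2\lesssim_\nu\mathcal E$.

By (6) and (12),
$$|R^2_n|^2\lesssim W_{n-1}\,(a_{n-1}/r_n)^2\,\mathbf 1_{r_n\ge10a_{n-1}}.$$
Since $|K_n|\asymp|s_n|$, (10) gives $\int|R^2_n|^2|K_n|^{-2}m(dp_n)\lesssim W_{n-1}$. Thus $\|R^2\|_-^2\lesssim\mathcal E$.

### Step 5. The term $R^3$

Fix $n\ge1$ and write $p=p_n$, $q=p_{n+1}$ and $Z=K_{n+1}$. We must bound $\|I_{n+1}(R^3_{n+1}/|Z|)\|^2$. We split the kernel into three regions.

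**(a) The singular region** $\mathcal N=\{|Z|\le\frac1{10}\min(\rho(p),\rho(q))\}$.

If $\phi_n\ne0$ here, then $r_{n+1}\le|Z|+|K_n|/2\le2a_n$, so $\chi_{a_n}(r_{n+1})=0$. Define
$$\tau(s)=\frac{s\cdot v_{n-1}}{\Sigma(s)}\,\chi_{a_{n-1}}(\rho(s)).$$
This function is **odd**, and
$$|\tau|\le|v_{n-1}|\,\rho/\Sigma,\qquad|\nabla\tau|\lesssim|v_{n-1}|/\Sigma.$$
Since $v_n=N(K_n)u(K_n)$ and $K_n=Z-q$, the kernel on $\mathcal N$ equals
$$\phi_{n-1}\;u(q)\cdot u(Z-q)\;\tau(s),\qquad s=p+\tfrac12K_{n-1}.$$
Averaging a kernel over the exchange $p\leftrightarrow q$ does not change its Wiener integral. This exchange preserves $\mathcal N$ and $Z$, and sends $s$ to $s'=Z-s$.

Suppose that $\tau(s)$ or $\tau(s')$ is nonzero at a point of $\mathcal N$. By (12), the numbers $\rho(s),\rho(s'),\rho(p),\rho(q)$ are then comparable and lie in $[8a_{n-1},\frac18]$, and $|Z|\le\rho(s)/8$. By (6), both $u(q)\cdot u(Z-q)$ and $u(p)\cdot u(Z-p)$ equal $\sigma+O(|Z|/\rho(s))$, where $\sigma=-1$ in (I) and $\sigma=1$ in (A). Oddness gives the cancellation
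$$|\tau(s)+\tau(s')|=|\tau(s)-\tau(s-Z)|\lesssim\frac{|v_{n-1}|\,|Z|}{\Sigma(s)} .$$
Thus the averaged kernel is $O\big(W_{n-1}^{1/2}|Z|/\Sigma(s)\big)$.

On its support, $p_1,\dots,p_{n-1}$ are ordered and have smaller $\rho$ than both $p$ and $q$. So (2) applies with $w=1$ and $C=2$. Change variables from $(p,q)$ to $(s,Z)$ and integrate over $|Z|\le\rho(s)/8$. By (16), the contribution is
$$\lesssim\int W_{n-1}\int_{r_{n-1}\le\rho(s)\le1}\frac{\rho(s)^2}{\Sigma(s)^2}\,ds\,dm^{n-1}\lesssim\int W_{n-1}\,y_{n-1}^{1/4}\,dm^{n-1}.$$

**(b) The region** $\{r_{n+1}\le20a_n\}\setminus\mathcal N$.

Here $\rho(q)\le21|K_n|$. Also $|Z|>\rho(K_n)/20$, since otherwise $\rho(p),\rho(q)\ge0.9\rho(K_n)$ and the point would lie in $\mathcal N$.

We apply (2) with $w=(\rho(q)/|K_n|)^{1/2}$. To check its hypothesis, fix a point $(p_1,\dots,p_n,q)$ of the support. Any permutation of it that lies in the support is determined by its last entry. If that entry is $q$ or $p_n$, the weight is at most $\sqrt{21}$. If it is $p_j$ with $j<n$, then $p_n$ is among the first $n$ entries. By (12) and (13), the permuted $|K_n|$ is then $\gtrsim|p_n|$, so the weight is $\lesssim8^{(j-n)/2}$. The weights therefore sum to $O(1)$.

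Put $k=Z-\Pi K_n$. Then $\rho(k)=\rho(q)$ and $|k|+\rho(K_n)\lesssim|Z|$. By scaling, the integral over this region satisfies
$$\int\frac{dq}{w\,|Z|^2}\lesssim\int_{\mathbb R^2}\frac{|K_n|^{1/2}\,dk}{\rho(k)^{1/2}\,(|k|+\rho(K_n))^2}\lesssim\Big(\frac{|K_n|}{\rho(K_n)}\Big)^{1/2}.$$
Using (9) for the variable $p_n$, the contribution is
$$\lesssim\int W_n\,(|s_n|/r_n)^{1/2}dm^n\lesssim(d/\nu)^{1/4}\int W_{n-1}\,y_{n-1}^{1/4}\,dm^{n-1}.$$

**(c) The region** $\{r_{n+1}>20a_n\}$.

Here the kernel is ordered and vanishes unless $r_{n+1}>1/20$, in which case $|Z|\gtrsim1$. As $m$ is finite, the contribution is $\lesssim\int W_n\,dm^n$.

Different values of $n$ are orthogonal, so $\|R^3\|_-^2\lesssim_\nu\mathcal E$.

### Step 6. The term $R^4$

For $j,k\ge1$, let $H_{j,k}$ be the term of $A_-I_{j+k}(\phi_{j+k})$ in which $p_j$ is integrated out. Its kernel is ordered, with total frequency $K_{j+k}-p_j$. Divided by the modulus of that frequency, the kernel is bounded by $\int|\phi_{j+k}|\,m(dp_j)$.

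Write $\rho_l=\rho(p_{j+l})$. In this step $C$ depends only on $V$. By (11), (12) and (6),
$$|\phi_{j+k}|\le C^k\,\frac{W_{j-1}^{1/2}}{\rho_k}\prod_{l=0}^k\frac{\rho_l}{\Sigma(p_{j+l})}\;\mathbf 1\{r_{j-1}\le\rho_0\le\dots\le\rho_k\le1\}.$$
By (7) and (5), $\int_{\rho(p)\le\rho_1}\rho(p)\Sigma(p)^{-1}m(dp)\lesssim\rho_1$. Integrate out $p_j$ with this bound, square, and apply (8) to the remaining $k$ variables:
$$\|H_{j,k}\|_-^2\le C^k\int W_{j-1}\int_{r_{j-1}\le\rho_1\le\dots\le\rho_k\le1}\frac{\rho_1^2}{\rho_k^2}\prod_{l=1}^k\frac{|D'(\rho_l)|}{D(\rho_l)}\,d\rho_l\;dm^{j-1}.$$
By (5), $\int_a^1r^{-2}|D'|D^{-1}dr\le a^{-2}/d$. Use this for $\rho_k,\dots,\rho_2$ in turn. The last integral, over $\rho_1$, equals $\log y_{j-1}$.

For fixed $k$, the $H_{j,k}$ lie in different chaoses. Hence
$$\Big\|\sum_jH_{j,k}\Big\|_-^2\lesssim C^kd^{1-k}\mathcal E .$$
Choose $d_0\ge4C$. The triangle inequality over $k$ then gives $\|R^4\|_-^2\lesssim\mathcal E$. This proves Proposition 7. ∎

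## 5. Proofs of the theorems

Let $\nu T\ge1$ and write $\mathsf D=\mathsf D_T$. For a parameter $L\ge1$, take
$$\kappa=\frac L{\sqrt{\nu T}},\qquad\delta^2=\frac{(\mathsf D/\nu)^\theta+\log L}{\nu\mathsf D}\ \ge\ \mathsf D^{-2}.$$
We have $0\le D((\nu T)^{-1/2})-\mathsf D\le d-\nu$, and hence $y_0\le\mathsf D/\nu$. Proposition 7 and (5) give
$$\nu+\Gamma_0=\mathsf D+O_\nu(1+\log L), \tag{18}$$
$$\frac{L}{\sqrt T}\|\phi\|+\nu^{-1/2}\|R\|_-+\|b_0\|_T\lesssim_\nu\delta\sqrt{\mathsf D}. \tag{19}$$
For $Q=0$, (3) and (14) yield
$$X^1_t=\mathcal M_t+\phi(\eta_0)-\phi(\eta_t)-\int_0^t(R-b_0)(\eta_s)\,ds, \tag{20}$$
where $\mathcal M_t=\sqrt{2\nu}\int_0^t(e_1+iK\phi)(\eta_s)\cdot dB_s$.

### The second moment

Take $Q=0$ and $L=1$. By (19), (20) and Lemma 5,
$$\|X_T^1-\mathcal M_T\|\lesssim_\nu\delta\sqrt{T\mathsf D}.$$
Moreover $\|\mathcal M_T\|^2=2Tz^2$, where $z=(\nu+\nu\|K\phi\|^2)^{1/2}$. Pair (14) with $\phi$ and use the skew-symmetry of $A$:
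$$z^2=\nu+\Gamma_0+\operatorname{Re}\langle\phi,R-b_0\rangle=\mathsf D+O_\nu\big(1+z\delta\sqrt{\mathsf D}\big).$$
Dividing $z^2-\mathsf D$ by $z+\sqrt{\mathsf D}$ gives $|z-\sqrt{\mathsf D}|\lesssim_\nu\delta\sqrt{\mathsf D}$. Therefore
$$\big|\,\|X^1_T\|-\sqrt{2T\mathsf D}\,\big|\lesssim_\nu\delta\sqrt{T\mathsf D}. \tag{21}$$

In case (A) with $\nu$ fixed, $\delta$ is of order $\mathsf D^{-1/4}$, that is, of order $(\log T)^{-1/6}$. This proves **Theorem 2**.

In case (I), $\delta=1/\nu$, and $\mathbb E|X_T|^2=2\|X_T^1\|^2$ by rotation invariance. So (21) proves the upper bound and the second assertion of Theorem 1.

### The isotropic lower bound for every $\nu$

Fix $\nu$, and let constants depend on it. Let $\psi$ be the sum of the odd chaos components of $\phi$. Since $b$ and $b_0$ lie in the first chaos and $A$ reverses parity, the even part of (14) reads
$$\nu|K|^2(\phi-\psi)-A\psi=R_{\rm even}.$$
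Hence $G^*\psi=-\nu|K|^2\phi+R_{\rm even}$, and
$$\|G^*\psi\|_-\le\nu\|K\phi\|+\|R\|_-\le C\sqrt{\mathsf D}.$$
Also $\|\psi\|\le\|\phi\|\le C\sqrt{T\mathsf D}$, and $\mathbb E[\psi b]=\Gamma_0\ge\mathsf D/2$ for large $T$. Lemma 6 gives $\|Y_T\|\ge c\sqrt{T\mathsf D}$. Since $\|X^1_T\|\ge\|Y_T\|-\sqrt{2\nu T}$ and $\mathsf D\to\infty$, this completes the proof of **Theorem 1**. ∎

### Proof of Theorem 3

Take $L=\mathsf D$. In both regimes $\mathsf D\to\infty$ and $\delta\to0$, and the constants in $\lesssim_\nu$ stay bounded.

*Finite-dimensional distributions.* Fix $\xi\in\mathbb R^2$. In case (A) take $Q=(\xi_1/\sqrt{2T\mathsf D},\ \xi_2/\sqrt{2\nu T})$. In case (I), rotation invariance lets us assume $\xi=\xi_1e_1$, and we take $Q=\xi/\sqrt{2T\mathsf D}$. Eventually $|Q|\le\kappa$, so Proposition 7 applies.

Put $\mu=\nu|Q|^2+\Gamma_0Q_1^2$. By (18), $\mu T\to|\xi|^2/2$. Since $G1=-\nu|Q|^2+iQ_1b$, (14) gives
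$$G(1+iQ_1\phi)=-\mu-iQ_1(R-b_0).$$
Let $f_t=\mathbb E[e^{iQ\cdot X_t}\mid\omega]$. Apply (3) to $1+iQ_1\phi$ and condition on $\omega$. By (19) and Lemma 5,
$$\sup_{t\le T}\Big\|f_t-1+\mu\int_0^tf_s\,ds\Big\|\lesssim_\nu|\xi|\,\delta .$$
Gronwall's lemma gives $\|f_{Tt}-e^{-|\xi|^2t/2}\|\to0$ for $t\le1$.

Now consider the joint characteristic function of finitely many consecutive increments. By the Markov property and the stationarity of $\eta$, the last factor can be replaced by its deterministic limit, with error $o(1)$. Induction gives convergence of the finite-dimensional distributions.

*Tightness.* It suffices to treat $X^1$, since $X^2$ has the same law in (I) and is Brownian in (A). We use (20), so now $Q=0$. Divide $[0,T]$ into $\lceil L^2\rceil$ intervals of equal length $h$, with endpoints $t_i$. We combine three facts.

First, by stationarity and (19),
$$\mathbb E\max_i|\phi(\eta_{t_i})|^2\lesssim L^2\|\phi\|^2=o(T\mathsf D).$$
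With Lemma 5, this shows that $\max_i|X^1_{t_i}-\operatorname{Re}\mathcal M_{t_i}|=o(\sqrt{T\mathsf D})$ in probability.

Second, $\|b\|_h^2\lesssim\nu^{-1}\log(2+\nu h)$. The $L^4$ part of Lemma 5 therefore gives
$$\mathbb E\sup_{t\le h}|X^1_t|^4\lesssim h^2\big(\nu+\nu^{-1}\log(2+\nu T)\big)^2.$$
So the probability that $X^1$ oscillates by more than $\varepsilon\sqrt{T\mathsf D}$ on one of the intervals is
$$\lesssim\varepsilon^{-4}\Big(\frac{\nu+\nu^{-1}\log(2+\nu T)}{\mathsf D^2}\Big)^2.$$
This tends to zero in both regimes.

Third, the continuous martingales $\hat M_t=\operatorname{Re}\mathcal M_{Tt}/\sqrt{2T\mathsf D}$ have stationary increments. By (19)–(21) and Lemma 5, they are bounded in $L^2$, and $\hat M_t$ differs from $X^1_{Tt}/\sqrt{2T\mathsf D}$ by $o(1)$ in $L^2$. Thus $\hat M_t$ converges in law to $B^1_t$. Doob's inequality gives
$$\limsup\,\mathbb P\Big(\sup_{s\le t}|\hat M_s|>2\varepsilon\Big)\le\varepsilon^{-1}\,\mathbb E(|B^1_t|-\varepsilon)_+=o(t)\qquad(t\downarrow0).$$
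Hence $\hat M$ is tight.

The three facts together show that $X^1_{T\cdot}/\sqrt{2T\mathsf D}$ is tight in $C[0,1]$. This proves Theorem 3. ∎
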